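\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\cut}{\backslash\!\backslash}
\newcommand{\NP}{{\sf NP}}
\newcommand{\coNP}{{\sf co\text{-}NP}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Ric}{Ric}

\title{On the complexity of knot equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

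\begin{document}

\begin{abstract}
We prove, unconditionally, that deciding whether two diagrams represent the same knot is in $\NP\cap\coNP$. In particular this holds for the recognition problem of every fixed knot. The same certificates place torus, satellite, hyperbolic, cabled and composite knot recognition in $\NP\cap\coNP$. Along the way we bound the systole of a hyperbolic knot from below by an inverse polynomial in its crossing number.
\end{abstract}

\maketitle

\section{Introduction}

The equivalence problem for knots asks whether two diagrams represent isotopic knots in $S^3$. It is decidable, by work of Haken, Hemion and Matveev (see \cite{matveev}), but the known bounds on its running time are towers of exponentials \cite{mij-knot,coward-lackenby}. Determining its complexity class is the first open problem in Lackenby's survey \cite{lackenby-elementary}.

Much more is known when one of the knots is fixed. Unknot recognition is in \NP{} by Hass, Lagarias and Pippenger \cite{hlp}. It is in \coNP{} by Kuperberg \cite{kuperberg}, assuming the generalized Riemann hypothesis (GRH), and by Lackenby \cite{lackenby-norm} in general. Baldwin and Sivek \cite{bs} proved that recognizing a given torus knot, or the class of all torus knots, is in \NP{}, and in \coNP{} assuming GRH. They recently showed \cite{bs-rh} that GRH can be replaced by the quasi-Riemann hypothesis for Dedekind zeta functions, of which a proof has been announced. Lackenby \cite{lackenby-reidemeister} proved that recognizing any fixed link is in \NP{}, with a polynomial that depends on the link. Haraway and Hoffman \cite{hh} showed that satellite knot recognition is in \NP{} and that hyperbolic knot recognition is in \coNP{}. According to \cite{bs-rh}, Baroni and Lackenby have announced that the latter problem is also in \NP{}.

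Our main result allows both knots to vary, and uses no number theory.

\begin{theorem}\label{thm:main}
The problem of deciding whether two oriented knot diagrams represent isotopic oriented knots is in $\NP\cap\coNP$.
\end{theorem}

\begin{corollary}
For every knot $K$, the $K$ recognition problem is in $\NP\cap\coNP$. So are the equivalence problem for unoriented knots and the problems of deciding whether a knot is amphichiral or invertible. All of these can be solved in polynomial space, and so in time $2^{\poly(n)}$ for diagrams with $n$ crossings. None is \NP{}-hard unless $\NP=\coNP$.
\end{corollary}

\begin{proof}
Each is a Boolean combination of a bounded number of instances of Theorem~\ref{thm:main}, and $\NP\cap\coNP$ is closed under such combinations.
\end{proof}

\begin{theorem}\label{thm:classes}
The recognition problems for torus knots, satellite knots, hyperbolic knots, cabled knots and composite knots are all in $\NP\cap\coNP$.
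\end{theorem}

\begin{remark}
We do not know whether these problems are in ${\sf P}$. Even for torus knots this would put unknot recognition in ${\sf P}$, since $K$ is unknotted if and only if $K\#T_{2,3}$ is a torus knot. We also do not treat links, or arbitrary triangulated 3-manifolds: the argument uses the diagram in an essential way.
\end{remark}

One ingredient may be of independent interest.

\begin{theorem}\label{thm:systole}
There is a constant $C$ such that if $K$ has a diagram with $n$ crossings, then every closed geodesic in a hyperbolic JSJ piece of its exterior has length at least $n^{-C}$.
\end{theorem}

Both halves of Theorem~\ref{thm:main} use the same certificate. It exhibits the JSJ decomposition of each knot, together with an approximate hyperbolic structure on each hyperbolic piece. From this data we can compare the knots deterministically. Theorem~\ref{thm:systole} shows that the hyperbolic structure can be described on a triangulation of polynomial size, and a stability theorem of Hamenst\"adt and J\"ackel \cite{hj} shows that an approximate structure is close to an exact one.

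The main difficulty is to certify that this geometric triangulation represents the same manifold as the one coming from the diagram. For this we construct a hierarchy whose surfaces have polynomial genus and can be cut along in three rounds. We show that in any triangulation these surfaces have spines of polynomial length, which lets us cut along them while remembering how to reglue. Finally, we show that the maps comparing the surfaces in two triangulations have only exponential complexity, so that they can be written as compressed words.

Many of the tools come from earlier work. The comparison of hierarchies goes back to Haken, with quantitative versions due to Mijatovi\'c \cite{mij-haken,mij-knot}, and hierarchies of bounded length appear in \cite{jaco}. Parallelity bundles, their annular simplification, and their use in finding short curves are due to Lackenby \cite{lackenby-composite,lackenby-core,lackenby-norm}. The idea of using an embedding in $S^3$ to control the genus in a hierarchy appears in his 2021 announcement of a quasi-polynomial unknot recognition algorithm. Our bound on chains of annuli follows \cite{cooper-long,bcsz}, and Section~\ref{sec:gluing} iterates the parallel arcs argument of Gordon and Litherland \cite{gl}. Straightened triangles were used to bound injectivity radii by White \cite{white}. Comparing manifolds through their geometric pieces is the strategy of \cite{kuperberg-homeo}.

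\subsection*{Organization}
Section~\ref{sec:background} reviews normal surfaces and compressed curves, and Section~\ref{sec:cutting} explains how to cut along a normal surface. We construct the hierarchy in Section~\ref{sec:hierarchy}, bound its gluing maps in Section~\ref{sec:gluing}, and use it to certify homeomorphisms in Section~\ref{sec:homeo}. Section~\ref{sec:systole} proves Theorem~\ref{thm:systole}, and Section~\ref{sec:geometry} treats approximate hyperbolic structures. Theorems~\ref{thm:main} and~\ref{thm:classes} are proved in Section~\ref{sec:main}.

\section{Normal surfaces and compressed curves}\label{sec:background}

Throughout, $n$ bounds the number of crossings in the input and $M$ is the exterior of one of the input knots. A quantity is \emph{small} if it is at most $\poly(n)$. The letter $E$ denotes a quantity of the form $2^{\poly(n)}$, which may change from one occurrence to the next. All polynomials are universal.

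Manifolds are compact and orientable, and surfaces are two-sided unless they arise as normal summands. We write $Z\cut S$ for $Z$ cut along $S$, and $S^\pm=S^+\cup S^-$ for the copies of $S$ in its boundary. We let $\xi(S)$ be $|\chi(S)|$ plus the number of components of $S$. A surface is \emph{essential} if it is incompressible, $\partial$-incompressible and not $\partial$-parallel. A manifold is \emph{simple} if it is irreducible and $\partial$-irreducible and has no essential annuli or tori.

\subsection{Normal surfaces}
The \emph{weight} of a surface is the number of points in which it meets the 1-skeleton. Given a graph $P\subset\partial Z$, a surface is \emph{$\partial$-incompressible relative to $P$} if, for every $\partial$-compressing disk missing $P$, its arc on the surface cuts off a disk missing $P$.

\begin{theorem}\label{thm:normal}
Let $Z$ be irreducible and triangulated with $t$ tetrahedra.
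\begin{enumerate}
\item \cite[Lemma~6.1]{hlp} Every fundamental normal surface has weight $2^{O(t)}$.
\item \cite{jo}, \cite[Theorem~4.1.36]{matveev}, \cite[Theorem~2.3]{mij-seifert} Let $P$ be a subgraph of the 1-skeleton of $\partial Z$ whose complement in $\partial Z$ is incompressible. Let $S$ be connected, incompressible, $\partial$-incompressible relative to $P$, not a sphere or a disk missing $P$, and normal of least weight under isotopies preserving $P$. If $G$ is a connected summand of $S$, then the frontier of a neighborhood of $G$ is incompressible and $\partial$-incompressible relative to $P$, and $G$ is not a sphere or a disk missing $P$.
\item \cite[Proposition~6.3.21]{matveev}, \cite[\S4]{mij-knot} If moreover $P=\emptyset$ and $S$ is essential, then $G$ is not a $\partial$-parallel torus.
\item \cite[Proposition~2.4]{mij-haken} If $\partial Z$ is incompressible, then the canonical annuli and tori of $Z$ have a normal representative of weight $2^{O(t^2)}$.
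\item \cite[Theorem~6.2]{jt} There are disjoint normal disks, each of weight $2^{O(t)}$, cutting $Z$ into pieces with incompressible boundary.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:weights}
Let $Z$ be irreducible with a small triangulation, and let $\xi(S)$ be small. Then $S$ is isotopic to a normal surface of weight at most $E$ in each of the following cases.
\begin{enumerate}
\item $Z$ is simple and $S$ is essential.
\item $Z$ contains no incompressible torus, and $S$ is closed and incompressible.
\item $Z$ contains no incompressible torus, $\partial Z$ is incompressible, $S$ is essential, and $\partial S$ is a shortest normal multicurve in its isotopy class, of length at most $E$. Here the isotopy fixes $\partial S$.
\item $Z=F\times I$ with $\chi(F)<0$, and $S=\alpha\times I$ for an essential, nonperipheral simple closed curve $\alpha\subset F\times\{0\}$ of small length.
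\end{enumerate}
\end{lemma}

\begin{proof}
Least weight representatives of disjoint surfaces can be made disjoint \cite{jr}, so assume that $S$ is connected, and write it as a sum of fundamental surfaces. In (1) every summand has $\chi<0$, so there are at most $|\chi(S)|$ of them. In (2) and (3) take $P$ to be the 1-skeleton of $\partial Z$. At most $E$ summands have boundary, each with $\chi\le1$, and the others have $\chi<0$. In (4), subdivide so that a neighborhood $A$ of $\alpha$ is a subcomplex, and let $P$ be the part of the 1-skeleton of $\partial Z$ outside the interiors of $A$ and $F\times\{1\}$. No summand is a disk, so all have $\chi=0$. A summand meeting $A$ is then an annulus isotopic to $S$.
\end{proof}

\subsection{Compressed curves}
A \emph{compressed} word or edge path is one given by a straight-line program, that is, by a list of rules each of which concatenates two earlier words.

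\begin{lemma}\label{lem:slp}
\leavevmode
\begin{enumerate}
\item Triviality of a compressed word in a surface group, or in a free product of hyperbolic surface groups and free groups, can be decided in time polynomial in the sizes of the word and the presentation. Conjugate tuples of compressed words in a surface group have a compressed conjugator of polynomial size.
\item Given the coordinates of a normal multicurve or arc system, and a list of points on it, one can compute in polynomial time the order of the points along it and compressed paths for the segments between them.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is in \cite{sss,en}. For (1), the torus is handled by homology. In a fixed hyperbolic group, the compressed word problem, simultaneous conjugators and centralizers can be computed in polynomial time \cite{hls}. Our groups embed explicitly in $\pi_1(\Sigma_2)*\Z$, which settles the word problem. For conjugacy, embed $\pi_1(\Sigma_g)$ in $\pi_1(\Sigma_2)$ with index $g-1$. A conjugator in the larger group can be moved into the smaller one using a small power of a generator of the centralizer, and then rewritten coset by coset.
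\end{proof}

Let $\Sigma,\Sigma'$ be triangulated surfaces, or unions of surfaces glued along circles, where each surface has $\chi\le0$. A \emph{compressed homeomorphism} $\Sigma\to\Sigma'$ consists of a compressed path for each edge, defining a map which respects the circles and surfaces and is homotopic through such maps to a homeomorphism. This can be verified in polynomial time. We check that each triangle maps to a trivial loop in the correct surface, that corresponding surfaces have the same topology, and that the map on each has degree $\pm1$. Such a map is a homotopy equivalence, and so is homotopic to a homeomorphism.

The \emph{distortion} of two triangulations $\cT,\cT'$ of a surface $F$ is one more than the least number of crossings between their 1-skeleta, after isotoping $\cT'$ rel $\partial F$. A \emph{reference system} for $\cT$ is a family of curves of small length. If $F$ is closed it is a filling pair of multicurves, and otherwise it is a set of disjoint arcs cutting $F$ into disks. We write $i$ for geometric intersection number, taken rel endpoints for arcs.

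\begin{lemma}\label{lem:distortion}
Let $\cT,\cT'$ be small triangulations of $F$ with distortion $\delta$ and reference systems $\fa,\fa'$. The following hold up to small factors.
\begin{enumerate}
\item $\delta$ equals $1+i(\fa,\fa')$, and a curve of $\cT$-length $L$ is homotopic to one of $\cT'$-length at most $\delta L$. Hence distortion is submultiplicative.
\item If $F$ is closed and a multicurve is a subcomplex of both triangulations, then $\delta$ is realized by an isotopy preserving that multicurve.
\item The identity of $F$ is represented by a compressed homeomorphism $(F,\cT)\to(F,\cT')$ of size $\poly(n,\log\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Curves can be pushed into the 1-skeleton, which gives the upper bounds in terms of $\delta$. Conversely, since the complement of $\fa\cup\partial F$ consists of disks, the 1-skeleton of $\cT$ can be isotoped into a thin neighborhood of this graph, following each of its edges a small number of times. The same holds for $\cT'$, and (1) follows. For (2), choose reference systems containing the multicurve. For (3), add the vertices of $\cT$ to $\cT'$, pull the edges of $\cT$ tight, and apply Lemma~\ref{lem:slp}(2).
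\end{proof}

\section{Cutting along normal surfaces}\label{sec:cutting}

A \emph{marking} of a manifold with torus boundary components is a basis $(\mu_j,\lambda_j)$ for the first homology of each of them. A marked triangulation is \emph{small} if it has a small number of tetrahedra and these classes are represented by edge cycles of small length.

Let $N$ be a hyperbolic manifold with nonempty toral boundary. We call $S\subset N$ a \emph{spanning surface} if it satisfies the following conditions.
\begin{itemize}
\item It is essential, minimizes the Thurston norm, and meets every boundary torus, and its components have $\chi<0$.
\item Every parabolic loop in $S$ is peripheral in $S$.
\item It is either a single fiber of a fibration of $N$, or has no component which is a fiber.
\end{itemize}

\subsection{Heights}
The lifts of an incompressible surface $S\subset Z$ to the universal cover are the edges of a tree. The \emph{height} of $g\in\pi_1(Z)$ is the supremum of the lengths of embedded paths in this tree which $g$ fixes.

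\begin{lemma}\label{lem:height}
Let $Z$ be irreducible with nonempty boundary, and let $S\subset Z$ be incompressible.
\begin{enumerate}
\item If $\pi_1(Z)$ contains no $\Z^2$, then every nontrivial element has height $O(\xi(S)^2)$.
\item If $S$ is a spanning surface and not a fiber, then so does every nontrivial element which is not parabolic.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider singular annuli in $Y=Z\cut S$ with nontrivial core and with ends on $S^\pm$, whose spanning arcs are not homotopic into $S^\pm$. An element of height greater than $k$ gives a chain of $k$ such annuli, each starting where the last one ended but on the other side of $S$. Every such annulus is homotopic into the characteristic submanifold of $(Y,S^\pm)$, which consists of $I$-bundles and solid tori \cite{js}. By induction, as in \cite{bcsz}, the loops which begin a chain of length $k$ are those homotopic into an essential subsurface $W_k\subset S^\pm$. Moreover $W_{k+1}\subset W_k$, and $W_{k+1}$ is determined by $W_k$. In case (2), a chain containing one peripheral loop contains only peripheral loops, and we discard the peripheral annuli of $W_k$. A strictly decreasing sequence of essential subsurfaces has length $O(\xi^2)$, so the sequence stabilizes at some $W$ after that many steps.

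Suppose that $W\neq\emptyset$. Every loop in $W$ is joined by an annulus to a loop whose copy on the other side of $S$ lies in $W$. The components with $\chi<0$ lie in $I$-bundles, so this embeds their union in itself, and hence permutes them up to isotopy. If there are such components, their boundary curves are permuted too. If not, each annular component leads to another.

There are thus two possibilities. The first is a periodic chain of simple closed curves, which in case (2) are nonperipheral. Such a curve is elliptic on the tree and commutes with a hyperbolic element, so it lies in a $\Z^2$ subgroup. This is excluded in both cases. The second is that $Z$ is a union of $I$-bundles glued along whole components of $S$, which in case (1) are closed. Then in case (1) the manifold $Z$ is closed. In case (2) some component of $S$ is a fiber or is null-homologous. These are excluded as well.
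\end{proof}

\subsection{Short spines}
Call $S$ \emph{tight} if it is normal, $\partial S$ is shortest in its isotopy class, and $S$ has least weight among isotopic surfaces with the same boundary. A normal surface cuts the tetrahedra into \emph{blocks}. All but a linear number of blocks are \emph{parallel}, meaning that they lie between two parallel normal disks. Any union of parallel blocks has a regular neighborhood in $Z\cut S$ which is an $I$-bundle, and we always thicken unions of normal disks and blocks in this way.

\begin{lemma}\label{lem:nofold}
Let $S$ be tight and incompressible in an irreducible manifold $Z$ with torsion-free fundamental group. Let $B$ be a component of the bundle formed by the parallel blocks. If $B$ carries a nontrivial loop, then it contains an embedded incompressible vertical annulus, and its fibers are not homotopic rel endpoints into $S^\pm$.
\end{lemma}

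\begin{proof}
Choose a two-sided simple closed curve in the base which is nontrivial in $Z$ and avoids the fibers contained in edges. The annulus $A$ over it misses the 1-skeleton. If the fibers are homotopic into $S^\pm$, then $A$ is parallel to an annulus $A'\subset S^\pm$ \cite[\S5]{waldhausen}. Replace $A'$ with $A$. If $A'$ meets the 1-skeleton, this reduces the weight. If not, take a path in the base from our curve to a fiber contained in an edge. It must leave $A$ on the side away from the region of parallelism. The rectangle over it guides an isotopy of the new surface which removes two points of intersection with that edge. Either way $S$ was not tight.
\end{proof}

A \emph{spine} of a normal surface is a set of its normal disks whose complement is a union of disks. A \emph{collared spine} is one whose complement consists of disks in the interior and collars of boundary components.

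\begin{proposition}\label{prop:spine}
Let $S$ be as in Lemma~\ref{lem:nofold}, with weight at most $E$ in a small triangulation and with $\xi(S)$ small.
\begin{enumerate}
\item If every nontrivial element has small height, then $S$ has a small spine.
\item If $S$ is a spanning surface and $\partial S$ has small length, then $S$ has a small collared spine.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a normal disk \emph{deep} if it has $k$ parallel disks on each side, where $k$ is a small number to be chosen. In case (2) we also require it to miss $\partial S$. Only a small number of disks are not deep. A nontrivial loop $\gamma$ in the union of the deep disks can be translated $k$ times in each direction through parallel blocks, so by Lemma~\ref{lem:nofold} it has height greater than $2k$.

For suitable $k$ there is no such loop in case (1). In case (2) every such loop is peripheral, by Lemma~\ref{lem:height}, unless $S$ is a fiber. Suppose that $S$ is a fiber with monodromy $\phi$, and that some such loop is nonperipheral. We may take $\gamma$ to be simple and of length at most $E$. Its $k$th translate is $\phi^{\pm k}(\gamma)$ and has the same length, so $i(\gamma,\phi^k\gamma)\le E$. Distance in the curve graph is at most $2+2\log_2 i$ \cite{hempel}, while a pseudo-Anosov map has stable translation length at least $c/\xi^2$ \cite{gadre-tsai}. This is impossible once $k$ is a large enough polynomial in $n$.

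Thus every component of the deep part lies in a disk or a collar. Fill in the holes of these components, and take the complement.
\end{proof}

\subsection{Retriangulating}

\begin{proposition}\label{prop:cut}
Suppose we are given a small triangulation of $Z$, a normal surface $S$ of weight at most $E$ with a small number of components, and a small spine $C$. In polynomial time we can verify this and construct a small triangulation of $Z$ in which $S$ and $C$ are subcomplexes. Boundary components missing $S$ are unchanged. On the others we obtain a compressed homeomorphism from the new triangulation to the old one, whose distortion is at most a small multiple of the length of $\partial S$.
\end{proposition}

\begin{proof}
The orbit-counting algorithm \cite{aht} checks that $S\ssm C$ consists of disks. Call a block \emph{exceptional} if it is not parallel or has a face in $C$. The other blocks form an $I$-bundle $\cB\subset Z\cut S$ whose horizontal boundary is planar. Its vertical boundary consists of a small number of faces of exceptional blocks, together with a small number of long strips in $\partial Z$ between parallel arcs of $\partial S$. We trace the strips using Lemma~\ref{lem:slp}(2). As in \cite[\S9]{lackenby-norm}, orbit counting then finds the components of $\cB$, their topology, and how they are attached. Replace each component with a small triangulation of the same bundle, in which each strip is a single rectangle. This gives a small triangulation of $Z\cut S$ containing the two copies of $C$.

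Glue these copies together. Each disk $\Delta$ of $S\ssm C$ now has two copies, triangulated differently. Insert a bigon between the two copies of each arc of $\Delta\cap\partial Z$, treating a full circle as an arc with a base point. Then cone off the resulting sphere. The result is $Z$, because a homeomorphism of a disk is determined up to isotopy by its boundary values. The map on the boundary sends the long sides of the rectangles to the traced paths, and collapses the bigons.
\end{proof}

For spanning surfaces we must also keep track of the marking.

\begin{proposition}\label{prop:collar}
Suppose we are given a small marked triangulation of $N$, and a spanning surface $S$ of weight at most $E$ with small boundary and a small collared spine $C$. In polynomial time we can construct a small triangulation of $N$ in which $S$ is a subcomplex, and compute the classes $\mu_j,\lambda_j$ in it. On any input, the algorithm either rejects or correctly retriangulates the marked manifold.
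\end{proposition}

\begin{proof}
Let $Q$ be the union of the collars in $S\ssm C$. Proceed as above, counting blocks which meet $\partial N$ as exceptional, but do not reglue along $Q$. This triangulates the manifold $N^\circ$ obtained by slitting $N$ along $Q$. There is a homeomorphism $(N^\circ,S\ssm Q)\to(N,S)$ supported near $Q$, and we must compute its effect on the homology of the boundary.

Let $\widehat Y$ be $N\cut S$ reglued along $C$ only. Since $C$ carries the fundamental group of each component of $S$, we have $\pi_1(\widehat Y)=\pi_1(N)$. The vertical boundary annuli of $\cB$, and the components of $\cB$, have trivial or cyclic image in this group. As $N$ is hyperbolic, $\pi_1(N)$ does not split over such a subgroup. It therefore fixes a vertex of the tree dual to the lifts of these annuli, and so is carried by a component $G$ of $\widehat Y\ssm\cB$.

The algorithm takes a small connected graph $d$ carrying the homology of such a component, and checks that $H_1(N,d)=0$. This graph is visible in both triangulations and misses $Q$. By excision, each $x\in H_1(\partial N)$ is homologous in $N\ssm d$ to a class on the boundary of a neighborhood of $d$. Moreover $H_1(\partial N)\to H_1(N\ssm d)$ is injective, because a surface missing $d$ is zero in $H_2(N,\partial N)\cong H^1(N)$. The same holds for $N^\circ$, so linear algebra finds the class on $\partial N^\circ$ corresponding to $x$.
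\end{proof}

\section{Hierarchies of small genus}\label{sec:hierarchy}

As in \cite[\S7]{hlp}, the diagram gives a small triangulation $\cT_0$ of $S^3$ with $M$ as a subcomplex. We may take its simplices to be geodesic for a round metric. Each torus $T\subset M$ has a preferred basis $(\mu_T,\lambda_T)$, defined up to overall sign: $\lambda_T$ is null-homologous on the side of $T$ away from the knot, and $\mu_T$ is null-homologous on the other side. We use these bases to mark the JSJ pieces of $M$.

\begin{lemma}\label{lem:linking}
\leavevmode
\begin{enumerate}
\item A polygon with $k$ sides bounds a 2-chain meeting any generic segment $O(k)$ times. Every edge cycle $z$ in $\cT_0$ bounds a simplicial 2-chain whose $\ell^1$ norm is at most a small multiple of the length of $z$.
\item If $a_1,a_2$ is a basis for $H_1(T)$ and all the linking numbers between $a_i$ and a push-off of $a_j$ are small, then $\mu_T,\lambda_T$ are small integer combinations of $a_1,a_2$.
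\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cone the polygon to a generic point. Intersecting the cone with the dual edges gives the simplicial chain. For (2), write $a_i=p_i\mu_T+q_i\lambda_T$. The linking numbers are the products $\pm p_iq_j$. Some $p_i$ and some $q_j$ are nonzero, so all four coefficients are small.
\end{proof}

\begin{lemma}\label{lem:jsj}
The JSJ tori of $M$ have a normal representative in $\cT_0$ of weight at most $E$ with a small spine. Proposition~\ref{prop:cut} then gives each JSJ piece a small marked triangulation.
\end{lemma}

\begin{proof}
Make the tori tight and apply Theorem~\ref{thm:normal}(4). Nontrivial elements have height at most two, since adjacent Seifert pieces have different fibers and hyperbolic pieces are simple. So Proposition~\ref{prop:spine} gives a small spine. It contains a basis for each torus consisting of polygons with a small number of sides, and Lemma~\ref{lem:linking} applies.
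\end{proof}

The next lemma is the reason we need a diagram. Its bounds depend only on $n$, and not on $X$.

\begin{lemma}\label{lem:cocycle}
Let $X\subset M$ be a simple submanifold whose boundary is nonempty and incompressible in $M$. Then $X$ has a small triangulation on which $H^1(X;\Z)$ is generated by cocycles with small entries. If $X$ is a JSJ piece, these take small values on each $\mu_j$ and $\lambda_j$.
\end{lemma}

\begin{proof}
Make $\partial X\ssm\partial M$ tight in $\cT_0$. Let $\cB\subset X$ be the bundle of parallel blocks and $G$ its complement, which is a polyhedron with a small number of faces. Since $X$ is simple, Lemma~\ref{lem:nofold} shows that $\cB$ carries only trivial loops. Its horizontal boundary therefore lies in disks. Thus $X$ has a small triangulation containing $G$, and $H_1(\partial X)$ is generated by polygons $c\subset\partial X\cap G$ with a small number of sides. Push these slightly out of $X$. By Alexander duality, the classes $\operatorname{lk}(\,\cdot\,,c)$ generate $H^1(X)$. By Lemma~\ref{lem:linking}, they are represented on $G$ by cocycles with small entries, and they take small values on any $\mu_j,\lambda_j$.

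It remains to extend these cocycles. The group $\pi_1(X)$ acts with trivial edge stabilizers on the tree dual to the lifts of the vertical boundary of $\cB$. It has one end, so it fixes a vertex, which corresponds to a component $G_0$ of $G$. Each component $U$ of $X\ssm G_0$ then carries only trivial loops and meets $G_0$ in a single annulus. On this annulus our cocycle is the coboundary of a function with small values. Extend the function by zero over the other vertices of $U$.
\end{proof}

The \emph{core} of an irreducible manifold $Y$ is obtained by compressing its boundary as far as possible, discarding balls, and removing a collar. The rest of $Y$ consists of one compression body $C$ for each component $\partial_+C$ of $\partial Y$, with $\partial_-C$ lying on the core. We allow $C$ to be a handlebody or a product.

\begin{proposition}\label{prop:hierarchy}
Let $N$ be a hyperbolic JSJ piece of $M$. There is a rooted tree of submanifolds $X\subset N$, with root $N$, as follows. Each $X$ is either a leaf homeomorphic to a closed surface times $I$, or contains an essential surface $S_X$ with nonempty boundary, in which case its children are the components of the core of $X\cut S_X$. Moreover:
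\begin{enumerate}
\item the number of nodes and all of the numbers $\xi(S_X)$ and $\xi(\partial X)$ are small;
\item $S_N$ is a spanning surface, and its boundary curves are small combinations of the $\mu_j,\lambda_j$;
\item no $\pi_1(X\cut S_X)$ contains $\Z^2$;
\item if $X\neq N$, then in any small triangulation of $X$ the multicurve $\partial S_X$ is isotopic to one of length at most $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
The restriction of $H^1(N)$ to each boundary torus is nonzero. A small combination of the cocycles in Lemma~\ref{lem:cocycle} is therefore nonzero on all of them. It is dual to a normal surface of small weight, so it has small Thurston norm. Choose an essential norm-minimizing representative with as many boundary components as possible. If it had a nonperipheral parabolic loop, the annulus theorem would give an embedded annulus from a nonperipheral curve on it to $\partial N$. Compressing along this annulus would preserve the class and the Euler characteristic and add two boundary components; compare \cite{cooper-long}. If the surface is a union of fibers, keep one of them. This defines $S_N$ and proves (2). Every $\Z^2$ in $\pi_1(N)$ is a cusp group, and $S_N$ cuts every cusp, which gives (3).

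Every other node $X$ is $\pi_1$-injective and has incompressible boundary with no tori. Suppose it is not a product; it is not a twisted $I$-bundle, since it lies in $S^3$. If $X$ contains an essential annulus, let $S_X$ be one of its canonical annuli, and then (4) follows from Theorem~\ref{thm:normal}(4). Otherwise $X$ is simple. Let $S_X$ be a homologically nontrivial component of an essential norm-minimizing surface dual to a nonzero class from Lemma~\ref{lem:cocycle}. It has boundary, because closed surfaces in $X\subset S^3$ are zero in $H_2(X,\partial X)$. Here (4) follows from Lemma~\ref{lem:weights}(1). In both cases $\xi(S_X)$ is bounded by one fixed polynomial in $n$.

The surfaces $\partial X$ are disjoint and incompressible, so they fall into a small number of parallelism classes by Kneser--Haken finiteness \cite{jaco}. Let $X'$ be a child of $X$ which is not a product. If every component of $\partial X'$ were parallel to a boundary component of an ancestor, then $X'$ would be $X$ minus a collar, and $S_X$ would be $\partial$-parallel. So the tree has small depth. At each depth there is a small number of nodes which are not products, again by Kneser--Haken finiteness. Passing to children increases the total of $|\chi(\partial X)|$ by at most $2\sum|\chi(S_X)|$. This proves (1).
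\end{proof}

\section{Bounding the gluing maps}\label{sec:gluing}

In this section $X$ is a node of the hierarchy, $S=S_X$ and $Y=X\cut S$. We show that two triangulations which nearly agree on $\partial X$ also nearly agree on $S$. The first step is to find enough surfaces in $Y$.

\begin{lemma}\label{lem:filling}
Given a small triangulation of $X$ with $S$ as a subcomplex, there is a small number of surfaces $R_l\subset Y$, with $|\chi(R_l)|$ and the length of $\partial R_l$ at most $E$, such that:
\begin{enumerate}
\item no nontrivial loop in $S^\pm$ can be homotoped in $S^\pm$ off all of the curves $\partial R_l$;
\item any arc in $R_l$ which is homotopic rel endpoints into $S^\pm$ is homotopic in $R_l$ into $\partial R_l\cap S^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attach a small number of tetrahedra to $S^\pm$ so that it has no interior vertices. This changes lengths by a factor of at most $E$. Let $P$ be the 1-skeleton of $\partial Y\ssm\operatorname{int}S^\pm$. A surface which is incompressible and $\partial$-incompressible relative to $P$ satisfies (2), by the loop theorem applied to the double along $S^\pm$. Given a nontrivial simple closed curve $c\subset S^\pm$, we will find such a surface of weight at most $E$ which crosses $c$ essentially. This suffices, since the subsurface filled by the boundaries can grow only a small number of times.

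By Proposition~\ref{prop:hierarchy}(3) and Thurston's hyperbolization theorem \cite{thurston}, the component of $Y$ containing $c$ has convex cocompact hyperbolic structures, and by the Ahlfors--Bers theory these realize every conformal structure on its boundary. An annulus of modulus $m$ around $c$ in the conformal boundary embeds in the quotient torus of $c$, which forces $c$ to have length at most $2\pi/m$. So the trace of $c$ takes infinitely many values, and has a pole at an ideal point of some curve of characters. By \cite{cs}, the fundamental group acts on a tree with $c$ hyperbolic. A dual surface of least complexity is incompressible and $\partial$-incompressible relative to $P$, and one of its components $R$ crosses $c$ essentially.

Give $R$ least weight and write it as a sum of fundamental surfaces. Since all vertices of $S^\pm$ lie on its boundary, we can regard its triangulation as an ideal one, and normal curves and arcs can be simultaneously made geodesic by normal isotopies. If no summand crossed $c$ essentially, then all of them would miss the geodesic $c$, and so would their sum. Thus some summand crosses $c$ essentially. Take it, or its double if it is one-sided, and apply Theorem~\ref{thm:normal}.
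\end{proof}

The fibered case needs a separate estimate, which bounds the size of a conjugator uniformly in the genus.

\begin{lemma}\label{lem:pa}
Let $\phi$ be a pseudo-Anosov map of a punctured surface $S$ with $\xi=\xi(S)$ small. Let $\fc,\fc'$ be filling collections of simple closed curves such that $i(\fc,\phi^m\fc)$ and $i(\fc',\phi^m\fc')$ are at most $E^m$ for all $m\geq1$. Then $i(\fc,\phi^j\fc')\le E$ for some $j$.
\end{lemma}

\begin{proof}
The dilatation $\lambda$ is at most $E$, and $\log\lambda\geq c/\xi$ by \cite{penner}. Give $S$ the invariant flat metric of area one, counting punctures as singular points. Write $x$ and $y$ for horizontal and vertical variation, so that $\phi$ multiplies them by $\lambda$ and $\lambda^{-1}$. In this proof a \emph{constant} lies between $\lambda^{-\poly(\xi)}$ and $\lambda^{\poly(\xi)}$.

First, $x(\sigma)y(\sigma)$ is at least a constant $\epsilon$ for every saddle connection $\sigma$. To see this, apply a power of $\phi$ so that $x(\sigma)$ and $y(\sigma)$ agree within a factor of $\lambda^2$. In the complement of the singular points, the subsurface filled by $\sigma,\dots,\phi^k\sigma$ grows with $k$ until it is invariant. So it is everything for some $k=O(\xi^2)$. The complementary regions are disks with at most one singular point, and the isoperimetric inequality gives $1\le C(k\lambda^k|\sigma|)^2$.

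Second, there is a constant $R$ such that every horizontal segment of length $R$ meets every vertical one. Indeed, $\phi$ has a Markov partition with $k=O(\xi)$ rectangles \cite{bh}. Their widths and heights form Perron--Frobenius eigenvectors of an integer matrix, so each set has ratios at most $\lambda^k$, and we may take them all to be constants. The $k^2$th power of the matrix is positive. A long horizontal segment crosses the image under $\phi^{k^2}$ of some rectangle, and hence crosses every rectangle. A long vertical segment crosses at least one.

Choose a constant $\eta<\min(R,\epsilon/27R)$. Call a straight segment \emph{wide} if $x=9R$ and $y\le\eta$, and \emph{tall} if $y=9R$ and $x\le\eta$. By the first step, at most one singular point lies within vertical distance $\eta$ of a wide segment. So part of it is the diagonal of an immersed rectangle of width $4R$ with no singular points. The analogous statement holds for tall segments. By the second step, every wide segment crosses every tall one.

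Now represent $\fc$ by a union of saddle connections, and apply a power of $\phi$ so that $x(\fc)$ and $y(\fc)$ agree within a factor of $\lambda^2$. At least half of $x(\phi^m\fc)$ comes from saddle connections of slope at most $2\lambda^{2-2m}$. For suitable $m=\poly(\xi)$, the first step shows that each of these has $x\geq9R$, and that its pieces with $x=9R$ are wide. So $\phi^m\fc$ contains at least $x(\fc)/36R$ wide segments, and similarly $\phi^{-m}\fc$ contains a tall one. Transverse crossings of flat geodesics are essential, so
\[ x(\fc)\le 36R\cdot i(\phi^m\fc,\phi^{-m}\fc)\le E. \]
Thus some iterate of $\fc$ has flat length at most $E$, and likewise for $\fc'$. Saddle connections have length at least $\sqrt\epsilon$. Each iterate is therefore made of at most $E$ segments of length at most $\sqrt\epsilon/4$, and any two such segments contribute $O(1)$ crossings.
\end{proof}

\begin{proposition}\label{prop:distortion}
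Let $\cT,\cT'$ be small triangulations of $X$ with $S$ as a subcomplex, whose distortion on $\partial X$ is $\delta$. After an isotopy of $\cT'$, at the end of which $S$ is again a subcomplex, the distortion on $S$ and on each component of $\partial X\cut\partial S$ is at most $E\delta$. Here $E$ does not depend on $\delta$.
\end{proposition}

\begin{proof}
Suppose first that $S$ is a fiber. By Lemmas~\ref{lem:weights}(4) and \ref{lem:distortion}, the monodromy multiplies the lengths of closed curves by at most $E$ in either triangulation. By Lemma~\ref{lem:pa}, after flowing $\cT'$ around the fibration some number of times, the distortion on $S$ is at most $E$ up to Dehn twists about $\partial S$.

In all cases, use Lemma~\ref{lem:distortion}(2) to make the 1-skeleta cross at most $E\delta$ times on $\partial X$. Let $\fa,\fa'$ be reference systems on $S$. If $X=N$, choose one component of $\partial S$ on each boundary torus and call it \emph{normalized}. By rotating that torus in the direction of $\partial S$, we arrange that some arc of $\fa$ and some arc of $\fa'$ ending there have relative twisting at most one about it.

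Let $R_l$ and $R'_m$ be the surfaces which Lemma~\ref{lem:filling} provides for $\cT$ and $\cT'$. We may assume that their boundaries cross at most $E\delta$ times outside $S^\pm$. Let $\Lambda^+$ and $\Lambda^-$ be the unions of the curves $\partial R_l\cap S^+$ and $\partial R_l\cap S^-$, viewed in $S$. Put $\Lambda=\fa\cup\Lambda^+\cup\Lambda^-$, and define $\Lambda'$ similarly. Straighten all of these curves rel endpoints, in a hyperbolic metric on $S$ with strictly convex boundary. Perturb them into general position so that no two lifts to the universal cover cross twice, and make each $R_l$ transverse to each $R'_m$. Then $\Lambda$ and $\Lambda'$ are graphs with at most $E$ edges, and each of $\Lambda^+,\Lambda^-,\Lambda'^+,\Lambda'^-$ cuts $S$ into disks.

A \emph{family} is a set of points lying on one edge $e$ of $\Lambda$ and one edge $e'$ of $\Lambda'$. Two distinct points $x,y$ of a family determine a loop $g(x,y)$, which runs from $x$ to $y$ along $e$ and returns along $e'$. It is nontrivial, since lifts do not cross twice. By Lemma~\ref{lem:distortion}(1), it suffices to show that every family has at most $E\delta$ points. We move families in two ways.

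\emph{Switching.} Suppose that we want $e$ to lie in $\Lambda^+$, and that it does not. Then $e$ lies in a disk $\Delta$ of $S\ssm\Lambda^+$. Between consecutive points of the family, $e'$ must leave $\Delta$, since their loop is nontrivial. Slide each point but the last along $e'$ until it first meets $\partial\Delta$, and keep those which land on the most popular edge. A family of size $s$ becomes one of size at least $(s-1)/E$. Since $\Delta$ is a disk, each new loop is conjugate to the old one by the path along which its base point slid. In the same way we can then arrange that $e'\subset\Lambda'^+$, or do both with the other sign.

\emph{Crossing $Y$.} Now suppose that $e\subset\partial R_l$ and $e'\subset\partial R'_m$ on the same side of $S$. Each point of the family begins an arc of $R_l\cap R'_m$. At most $E\delta$ of these arcs end outside $S^\pm$, and we discard them. None of the others is homotopic rel endpoints into $S^\pm$. Otherwise, by Lemma~\ref{lem:filling}(2), its endpoints would be joined by homotopic paths in $\partial R_l$ and $\partial R'_m$, and two lifts would cross twice.

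Call two arcs parallel in $R_l$ if they cobound a rectangle whose other sides lie in single edges of $\Lambda$. The arcs are disjoint, and both $|\chi(R_l)|$ and the number of edges are at most $E$, so there are at most $E$ parallelism classes. The same holds in $R'_m$. Keep the largest set of arcs which are parallel in both surfaces. Their other endpoints form a family of size at least $(s-E\delta)/E$. The two rectangles between a pair of arcs give a homotopy from their old loop to their new one. In the universal cover the arcs join distinct lifts of $S$.

We now alternate these moves, each time switching to the side of $S$ opposite the one on which we arrived. After $k$ rounds, a family of size $s$ has become one of size $s_k$ with
\begin{equation}\label{eq:walk}
s\le E^k(s_k+\delta).
\end{equation}
The group generated by the loops of the final family fixes a path of $k+1$ edges in the tree dual to $S$. If $X\neq N$, then Lemma~\ref{lem:height}(1) gives $s_k\le1$ for a small $k$, and we are done.

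Let $X=N$. We claim that a family has size at most $E\delta$ if its loops lie in the subgroup generated by a boundary curve. The fixed set of this subgroup in the tree is a line, whose edges correspond cyclically to the components of $\partial S$ on one torus. After a small number of rounds, the loops are therefore powers of a normalized component $\beta$. The $s_k$ points then lift to crossings of a single lift of a curve of $\Lambda$ with a single lift of a curve of $\Lambda'$ in the annular cover associated to $\beta$. Both curves are simple, so unless both lifts end on $\beta$ they cross at most twice. If both do, their relative twisting is at most $E$, by the normalization and because two curves of $\Lambda$, or two of $\Lambda'$, cross at most $E$ times. The claim follows from \eqref{eq:walk}.

If $S$ is not a fiber, then by Lemma~\ref{lem:height}(2) the loops of any family generate, after a small number of rounds, a group of peripheral elements. Such a group is cyclic, so the claim and \eqref{eq:walk} finish the proof. If $S$ is a fiber, it only remains to bound the twisting of $\fa'$ relative to $\fa$ about each component of $\partial S$. Twisting $\tau$ times produces a family as in the claim with at least $|\tau|/E-E$ points, so $|\tau|\le E\delta$.
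\end{proof}

\section{Certifying homeomorphisms}\label{sec:homeo}

We begin with compression bodies.

\begin{lemma}\label{lem:compression}
Let $C,C'$ be compression bodies with small triangulations, where $\partial_-C$ and $\partial_-C'$ contain no tori.
\begin{enumerate}
\item If a compressed homeomorphism $f:\partial C\to\partial C'$ of small size extends over $C$, taking $\partial_+C$ to $\partial_+C'$, then this can be certified in polynomial time. The certificate also proves that $C$ and $C'$ are compression bodies.
\item For two small triangulations of $C$, the distortion on $\partial_-C$ is at most $E$ times the distortion on $\partial_+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the disks of Theorem~\ref{thm:normal}(5), and make them a subcomplex by Proposition~\ref{prop:cut}, using the empty spine. They cut $C$ into balls and products, which can be certified by \cite{ivanov,schleimer} and \cite[Theorem~12.1]{lackenby-norm}. Each product joins a component $F$ of $\partial_-C$ to a surface $\widehat F$ made of part of $\partial_+C$ and some of the disks.

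Choose a reference system on $F$ which generates $H_1(F)$. By Lemma~\ref{lem:weights}(4), each of its curves $\alpha$ is joined to a curve $\widehat\alpha\subset\widehat F$ by a normal annulus of weight at most $E$. By Lemma~\ref{lem:distortion}, the product structure is thus given by compressed homeomorphisms $F\to\widehat F$ and $\widehat F\to F$ of small size. We certify them by exhibiting the annuli, checking that $\alpha$ maps to a conjugate of $\widehat\alpha$, and checking the action on homology. This is enough, because a mapping class which preserves each curve of a filling system has finite order, and so is trivial if it acts trivially on homology.

We now have an explicit identification of $\pi_1(C)$ with the free product of the groups $\pi_1(F)$ and a free group. We also have compressed descriptions of the map from $\pi_1(\partial_+C)$ to this group, and of loops in $\partial_+C$ representing its generators. Do the same for $C'$, and check that the two have the same topological type.

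Next, check by Lemma~\ref{lem:slp} that $f$ takes the boundary of each disk to a trivial loop in $C'$. Then $f|_{\partial_+C}$ induces a surjection $\pi_1(C)\to\pi_1(C')$. These groups are isomorphic and Hopfian, so the surjection is an isomorphism, and by Dehn's lemma $f|_{\partial_+C}$ extends to a homeomorphism. Finally, compose the induced map on $\pi_1(F)$ with the retraction onto $\pi_1(f(F))$, and verify with a compressed conjugator that it agrees with $f|_F$. This proves (1).

For (2), isotope $\widehat\alpha$ off the disks to get a curve $\alpha_+\subset\partial_+C$ of length at most $E$ which cobounds an annulus with $\alpha$. Do the same for a reference curve $\alpha'$ of the second triangulation. Put $\alpha$ and $\alpha'$ in minimal position. Then no arc of intersection of the two annuli has both ends on $F$, so $i(\alpha,\alpha')\le i(\alpha_+,\alpha'_+)$. Now apply Lemma~\ref{lem:distortion}(1).
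\end{proof}

\begin{theorem}\label{thm:homeo}
Let $N$ be a hyperbolic JSJ piece of $M$, and let $\cT,\cT'$ be small marked triangulations of $N$. There is a certificate, verifiable in $\poly(n)$ time, that they represent homeomorphic marked manifolds.
\end{theorem}

\begin{proof}
Fix the hierarchy of Proposition~\ref{prop:hierarchy}. Let $\cF$ be the union of the surfaces $\partial X$ for $X\neq N$, and let $Z_X$ be $X$ with its children removed. For each of the two triangulations, the certificate contains:
\begin{enumerate}
\item normal coordinates and a collared spine for $S_N$;
\item normal coordinates and a spine for $\cF\subset N\cut S_N$, in the triangulation produced from (1) by Proposition~\ref{prop:collar};
\item normal coordinates and a spine for each other $S_X\subset Z_X$, in the triangulation produced from (2) by Proposition~\ref{prop:cut}.
\end{enumerate}
Applying Proposition~\ref{prop:cut} to (3) and cutting presents each manifold as a union of compression bodies, among which we count the product leaves. The rest of the certificate consists of:
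\begin{enumerate}
\setcounter{enumi}{3}
\item a correspondence between the two decompositions, with a compressed homeomorphism on each $\partial X\cup S_X$ and on the boundary of each product leaf;
\item compressed inverses for the boundary maps produced from (3);
\item the certificates of Lemma~\ref{lem:compression} for the maps which (4) and (5) induce on the boundaries of the compression bodies.
\end{enumerate}
To verify it, we carry out the three rounds of cutting, check (4)--(6), and check that the map on $\partial N$ preserves the marking. If all of this succeeds, then the homeomorphisms of the compression bodies glue to the desired homeomorphism.

We must show that a small certificate exists. In (1), the curves $\partial S_N$ can be made short by Proposition~\ref{prop:hierarchy}(2). Lemma~\ref{lem:weights}(1), followed by an isotopy near $\partial N$, shows that a tight representative has weight at most $E$. In (2) and (3), the weight bounds come from Lemma~\ref{lem:weights}(2,3) and Proposition~\ref{prop:hierarchy}(4). The spines exist by Lemma~\ref{lem:height} and Proposition~\ref{prop:spine}. Since there are only three rounds, all of the triangulations are small. The boundary maps produced from (3) have distortion at most $E$, so (5) exists.

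For (4), we descend the tree. After the first round the markings have coordinates at most $E$ in both triangulations, so the distortion on $\partial N$ is at most $E$. Suppose the distortion on $\partial X$ is $\delta$. The third round changes it by a factor of at most $E$. Proposition~\ref{prop:distortion} then bounds the distortion on $\partial X\cup S_X$, and hence on $\partial(X\cut S_X)$, by $E\delta$. Lemma~\ref{lem:compression}(2) gives a bound of the same form on the boundary of each child. None of these factors depends on $\delta$ or on the node, and the tree has small depth. So all of the distortions are at most $2^{\poly(n)}$, and Lemma~\ref{lem:distortion}(3) provides (4). Lemma~\ref{lem:compression}(1) provides (6).
\end{proof}

\section{Linking numbers and systoles}\label{sec:systole}

Let $N$ be a hyperbolic JSJ piece of $M$, and give its interior the complete hyperbolic metric. We show that linking numbers in $S^3$ are controlled by this metric.

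\begin{proposition}\label{prop:linking}
The volume of $N$ is small. Fix $c>0$. Let $\omega$ be a closed 2-form with compact support in the interior of $N$, and let $\theta$ be a primitive of $\omega$ on $S^3$. Let $a\subset N$ be a closed curve of length at most $\ell$, where $\ell\geq1$. Suppose that along $a$, both the injectivity radius and the distance to the support of $\omega$ are at least $c$. Then
\[ \Big|\int_a\theta\Big|\le\poly(n)\,\ell\,\|\omega\|_\infty. \]
\end{proposition}

\begin{proof}
Isotope $N$ so that its interior contains no vertex of $\cT_0$. The lifts of this interior to $\widetilde M$ are copies $P$ of $\HH^3$. Define $p_P$ on $\widetilde M$ to be the identity on $P$, and to send each component of $\widetilde M\ssm P$ to the corresponding parabolic point of $P$.

Given $x,y\in\widetilde M$, choose a path $u$ between them. For each $P$ choose a 2-chain $D_P$ whose boundary is $p_P(u)$ minus the geodesic $[p_Px,p_Py]$. Set
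\[ b(x,y)=\int_u\theta-\sum_P\int_{D_P}\omega. \]
By Stokes' theorem this is independent of the choices, and so invariant under $\pi_1(M)$. It equals $\int_{[x,y]}\theta$ if $x$ and $y$ lie in the same $P$, and $\int_u\theta$ if $u\subset\partial\widetilde M$. Moreover, $b(x,y)+b(y,z)-b(x,z)$ is the sum over $P$ of the integrals of $\omega$ over the geodesic triangles spanned by $p_Px,p_Py,p_Pz$. Such a triangle is degenerate unless $P$ contains one of the points or is their median in the JSJ tree. Hence
\begin{equation}\label{eq:defect}
|b(x,y)+b(y,z)-b(x,z)|\le4\pi\|\omega\|_\infty.
\end{equation}
Regard $b$ as a 1-cochain on $M$, and extend it to the other edges of $\cT_0$ by integrating $\theta$. Its coboundary is at most $4\pi\|\omega\|_\infty$ on every triangle. So by Lemma~\ref{lem:linking}(1), every edge cycle $z$ of length $|z|$ satisfies
\begin{equation}\label{eq:cycle}
|b(z)|\le\poly(n)\,|z|\,\|\omega\|_\infty.
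\end{equation}

Fix one $P$, and replace each lifted simplex by the ideal simplex spanned by the images of its vertices under $p_P$. Modulo $\pi_1(N)$, each simplex of $\cT_0$ has at most two lifts with three or more distinct image vertices. The straightened tetrahedra cover $N$ with degree one, since straightening is homotopic to $p_P$ relative to the cusps. Their total volume is small, so $N$ has small volume. The straightened triangles have small total area.

Replace $a$ by a nearby polygon with $O(\ell)$ short geodesic sides and random vertices. This does not change $\int_a\theta$. By the area and volume bounds, for some choice the straightened tetrahedra meet the sides of $a$ in at most $\poly(n)\ell$ segments $[x,y]$. We count a passage through a flat tetrahedron as a segment of length zero. Since the degree is one, $\int_a\theta$ is the signed sum of the numbers $b(x,y)$.

Choose a vertex $v_\sigma$ of each tetrahedron $\sigma$. By \eqref{eq:defect}, a segment in $\sigma$ contributes $b(v_\sigma,y)-b(v_\sigma,x)$, up to an error $O(\|\omega\|_\infty)$. The terms at the vertices of $a$ cancel. At a point $x$ on a face shared by $\sigma$ and $\sigma'$, the two terms combine to $\pm(b(v_\sigma,x)-b(v_{\sigma'},x))$. Up to the same error, this is the value of $b$ on a path of at most two edges between $v_\sigma$ and $v_{\sigma'}$. These paths add up to a cycle $z$ with $|z|\le\poly(n)\ell$, and \eqref{eq:cycle} completes the proof.
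\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:systole}]
Let $V$ be a Margulis tube of radius $R$ around a geodesic $\gamma$. The area of $\partial V$ is $2\pi\operatorname{length}(\gamma)\sinh R\cosh R$, and is at least a universal constant. So it suffices to show that $e^R$ is small, and we may assume that $R\geq2$. The torus $\partial V$ has area $O(\operatorname{vol}N)$ and systole bounded below, so it has a homology basis of small length. One basis curve $a$ has nonzero linking number with $\gamma$. A meridian disk of radius $R-1$ has area comparable to $e^R$, so $\gamma$ is Poincar\'e dual to a form $\omega$ supported in the tube of that radius, with $\|\omega\|_\infty=O(e^{-R})$. Proposition~\ref{prop:linking} gives $1\le|\operatorname{lk}(a,\gamma)|\le\poly(n)e^{-R}$.
\end{proof}

\begin{corollary}\label{cor:cusp}
On a cusp torus of $N$ whose systole is a fixed constant below the Margulis constant, the classes $\mu_j,\lambda_j$ have small length.
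\end{corollary}

\begin{proof}
The torus has small area, so it has a basis $a_1,a_2$ of small length. Each $a_j$ is dual to a form of small norm supported a bounded distance further into the cusp. Apply Proposition~\ref{prop:linking} and Lemma~\ref{lem:linking}(2).
\end{proof}

\section{Certifying hyperbolic structures}\label{sec:geometry}

\begin{definition}\label{def:approx}
An \emph{approximate structure} with parameter $t$, given in unary, consists of the following.
\begin{enumerate}
\item A marked simplicial triangulation of size at most $t$ of a connected manifold with nonempty toral boundary. We cone each boundary torus to an ideal vertex.
\item For each vertex, a geodesic embedding of its closed star, with rational coordinates in the upper half-space. The target is $\HH^3$ for a finite vertex, and the quotient of $\HH^3$ by a lattice of translations for an ideal one.
\end{enumerate}
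We require that finite edges have length at most $1$, and that each tetrahedron contains a ball of radius $1/t$ within distance $1$ of its finite vertices. We also require that the different realizations of each tetrahedron be congruent up to an error $\epsilon=2^{-t^C}$, for a large universal constant $C$.
\end{definition}

These conditions can be checked in polynomial time.

\begin{lemma}\label{lem:exists}
Every hyperbolic JSJ piece $N$ of $M$, with its marking, has an approximate structure with any sufficiently large polynomial in $n$ as its parameter.
\end{lemma}

\begin{proof}
Remove the cusps along the tori of Corollary~\ref{cor:cusp}. By Proposition~\ref{prop:linking} and Theorem~\ref{thm:systole}, what remains has small volume and injectivity radius at least $1/\poly(n)$. Choose $r=1/\poly(n)$ much less than this. Take a maximal $r$-separated set on the tori, together with a maximal $r$-separated set among the points at distance at least $r$ from them. Perturb each point randomly by at most $r/10$, keeping those on the tori on the tori. The number of points is small. So with positive probability, every triple of nearby points on a torus spans a triangle of inradius at least $1/\poly(n)$, and every quadruple of nearby points not all on a torus spans a tetrahedron with the same bound.

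The Delaunay tessellation of this set \cite{deblois} consists of tetrahedra of diameter $O(r)$ and one cell for each cusp. Subdivide the latter by coning its triangulated boundary to the cusp. The marking is short by Corollary~\ref{cor:cusp}. Now round the coordinates.
\end{proof}

For the converse we use the following special case of \cite[Theorem~2]{hj}. Here $d(x)$ is the distance from $x$ to the thick part, and $\operatorname{Rm}$ is the curvature tensor.

\begin{theorem}[Hamenst\"adt--J\"ackel]\label{thm:hj}
There are constants $\eta_0,C_0>0$ with the following property. Let $g$ be a complete metric of finite volume on a 3-manifold, and let $\eta\le\eta_0$. Suppose that $|\sec+1|\le\eta$ and $|\nabla\Ric|\le1$ everywhere, that $|\sec+1|$, $|\nabla\operatorname{Rm}|$ and $|\nabla^2\operatorname{Rm}|$ are at most $\eta e^{-3d(x)}$ at every $x$ in the thin part, and that
\[ e^{5d(x)/4}\int e^{-3d(x,y)/2}\,|\Ric+2g|^2(y)\,dy\le\eta^2 \]
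for all $x$. Then there is a hyperbolic metric $g_0$ with $\|g-g_0\|_{C^2}\le C_0\eta^{1/2}$.
\end{theorem}

\begin{lemma}\label{lem:sound}
A manifold with an approximate structure is hyperbolic. The structure determines the holonomy along any edge path of length $\ell$, up to a global conjugation, with error at most $2^{\poly(t,\ell)}\epsilon^{1/2}$.
\end{lemma}

\begin{proof}
We build a smooth metric using the handle decomposition dual to the coned triangulation, in which the cell dual to an ideal vertex is a cusp. Each handle is a region in one of the given charts, and we can take the overlaps to have width at least $1/\poly(t)$. The 0-handles and 1-handles can be glued by exact isometries which approximate the face identifications. Attach the 2-handles next, and then the 3-handles and cusps. At each stage the attaching region is covered by charts which, after composing with isometries, agree with the chart of the new handle to within $2^{\poly(t)}\epsilon$ in $C^5$. Average them with a partition of unity to get the attaching map.

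The result is the interior of the given manifold, with an atlas whose transition maps are within $2^{\poly(t)}\epsilon$ of isometries. Averaging the metrics of the charts gives a complete metric $g$ of finite volume. It is exactly hyperbolic outside a compact set $U$ of diameter and volume $\poly(t)$, and on $U$ the curvature errors in Theorem~\ref{thm:hj} are at most $2^{\poly(t)}\epsilon$. Since $d(x)\le d(x,U)+\poly(t)$, that theorem applies with $\eta=2^{\poly(t)}\epsilon$. Our charts are therefore within $2^{\poly(t)}\epsilon^{1/2}$ of isometric charts for $g_0$, and the holonomy is a product of $\ell$ transition maps.
\end{proof}

\begin{proposition}\label{prop:compare}
Suppose that $N$ and $N'$ have approximate structures with parameter $t$, and distinguished boundary tori $T_0$ and $T_0'$. Consider the homeomorphisms $N\to N'$ which take $T_0$ to $T_0'$ and each $(\mu_j,\lambda_j)$ to some $\pm(\mu'_k,\lambda'_k)$. We can list the resulting bijections of boundary tori, with their signs, in $\poly(t)$ time.
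\end{proposition}

\begin{proof}
Normalize the holonomy groups $\Gamma,\Gamma'$ so that $\mu_0$ and $\mu_0'$ act by $z\mapsto z+1$, and $\lambda_0,\lambda_0'$ translate by numbers with positive imaginary part. By Mostow--Prasad rigidity, each homeomorphism in question is induced by a map $z\mapsto\pm z+w$ conjugating $\Gamma$ to $\Gamma'$.

Let $H,H'$ be horoballs at $\infty$ whose boundaries are at the height of the triangulated tori. The volume is at most $\poly(t)$ and these tori have area at least $1/\poly(t)$. So some other translate $gH$ lies within distance $O(\log t)$ of $H$, and the conjugating map takes it to within $O(\log t)$ of a translate $g'H'$ at distance $O(\log t)$ from $H'$. Only $\poly(t)$ lifted tetrahedra meet the $O(\log t)$-neighborhood of a fundamental domain for either torus. Enumerating them gives a choice of $g$, and $\poly(t)$ candidates for $g'(\infty)$ modulo translations. This leaves $\poly(t)$ candidates for the conjugating map, each known to the precision of Lemma~\ref{lem:sound}.

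Both groups have presentations of size $\poly(t)$, whose generators move a base point a distance $\poly(t)$. Given a matrix with the same bound on displacement, we can decide whether it is close to an element of $\Gamma'$, and find that element. To do so, follow the geodesic from the base point to its image through the tessellation, using integer division to skip across cusps. Accept a candidate if it conjugates each generator of $\Gamma$ to within $\epsilon^{1/4}$ of an element of $\Gamma'$, and vice versa.

Every true conjugation is accepted. Conversely, nontrivial elements of either group are at least $2^{-\poly(t)}$ from the identity. The polynomials here do not depend on the constant $C$ of Definition~\ref{def:approx}. So for large $C$, an accepted candidate sends relators to the identity and defines mutually inverse homomorphisms. By rigidity these come from an isometry, which is close to the candidate. We read off its action on the cusps and their lattices, and keep it if it respects the markings.
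\end{proof}

\section{Knot equivalence is in $\NP\cap\coNP$}\label{sec:main}

Recall the structure of the JSJ decomposition of a knot exterior \cite{js,budney}. The pieces form a tree, rooted at the piece containing $\partial M$. Each piece has an outer torus $T_0$ and inner tori $T_1,\dots,T_r$, and the part of $M$ beyond each of these is the exterior of a nontrivial knot $J_j$ with meridian $\mu_j$ and longitude $\lambda_j$. A Seifert fibered piece with incompressible boundary, other than $T^2\times I$, is a torus knot exterior if $r=0$, a cable space if $r=1$, and a composing space if $r\geq2$. In the last two cases we choose signs so that each $\mu_j$ is homologous to a positive multiple of $\mu_0$.

\begin{theorem}\label{thm:certificate}
Every nontrivial knot with an $n$-crossing diagram has a certificate, verifiable in $\poly(n)$ time, which exhibits its JSJ tree and the type of each piece. It includes the parameters of each torus knot and cable, and an approximate structure on each marked hyperbolic piece.
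\end{theorem}

\begin{proof}
The certificate consists of:
\begin{enumerate}
\item normal coordinates and a spine for the JSJ tori, and short cycles representing their markings, from Lemma~\ref{lem:jsj};
\item for each hyperbolic piece, an approximate structure from Lemma~\ref{lem:exists}, and a certificate from Theorem~\ref{thm:homeo} that its triangulation represents that marked piece;
\item for each other piece, a certificate that it is Seifert fibered \cite{jackson};
\item for each torus knot exterior, a normal annulus cutting it into two certified solid tori, as in \cite[\S4]{bs};
\item for each cable space, a choice of $m\in\{0,2\}$, and a certificate as in (4) for its Dehn filling along $\lambda_1+m\mu_1$.
\end{enumerate}

To verify it, we cut along the tori using Proposition~\ref{prop:cut}, check the markings by computing homology, and check the certificates for the pieces. In (4), the core of the annulus represents $|p|$ and $|q|$ times a generator in the two solid tori, and its boundary slope is $pq$. We check that $|p|,|q|\geq2$, and this identifies $T_{p,q}$. In (5), we compute the winding number $q$ from homology and check that $q\geq2$. For the $(p,q)$ cable space the filling is the exterior of $T_{p-mq,q}$. This is knotted for at least one choice of $m$, and then it determines $p$. Finally, we check that no two composing spaces are adjacent.

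If these checks succeed, then every piece has incompressible boundary, and by induction from the leaves each torus bounds a nontrivial knot exterior. Adjacent Seifert pieces have different fibers, so the tori form the JSJ decomposition.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:classes}]
For each input knot we supply either a certificate of unknottedness \cite{hlp} or the certificate of Theorem~\ref{thm:certificate}, using a common parameter $t$. Such certificates always exist. It is therefore enough to answer each question in polynomial time from any valid certificates, since they then certify both positive and negative answers.

A nontrivial knot is a satellite if and only if its tree has more than one vertex. It is a torus knot or hyperbolic if and only if its only piece is of that type. It is cabled or composite if and only if its root is a cable space or a composing space, respectively. This proves Theorem~\ref{thm:classes}.

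For Theorem~\ref{thm:main}, we may assume that both knots are nontrivial. Each vertex $v$ of either tree determines an oriented knot $J_v$, whose exterior is the union of the pieces at and below $v$. For each $v$ in the first tree, $v'$ in the second, and sign $s$, we decide whether $J_v$ is isotopic to $sJ_{v'}$, where $-J$ denotes the reverse of $J$. We work upward from the leaves. By uniqueness of the JSJ decomposition, the pieces at $v$ and $v'$ must have the same type. Given this, the knots are isotopic exactly under the following conditions.
\begin{itemize}
\item For torus knots, the parameters describe the same torus knot.
\item For cables, the parameters agree and the companions satisfy $J_1=sJ_1'$.
\item For composing spaces, there is a bijection $\pi$ of the summands with $J_j=sJ'_{\pi(j)}$ for all $j$. This is a bipartite matching problem.
\item For hyperbolic pieces, some entry of the list in Proposition~\ref{prop:compare} has sign $s$ on the outer torus, and has bijection $\pi$ and signs $s_j$ on the inner tori with $J_j=s_jJ'_{\pi(j)}$ for all $j$.
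\end{itemize}
Each condition can be tested in polynomial time from the answers already computed. The answer for the two roots, with $s=+1$, decides whether the input knots are isotopic.
\end{proof}

\end{document}
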